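\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{booktabs,enumitem}
\usepackage[a4paper,total={6.5in,9.7in}]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\Input}{\item[\textbf{Input:}]}
\newcommand{\Output}{\item[\textbf{Output:}]}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcounter{subroutine}
\newcommand{\spec}[4]{\stepcounter{subroutine}\par\medskip\noindent
\textbf{Subroutine~\thesubroutine.} \textsc{#1}\par\noindent
\textbf{Input.} #2\par\noindent\textbf{Output.} #3\par\noindent
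\textbf{Implementation.} #4\par\medskip}

\title{Almost-Linear-Time Algorithms for\\Recognizing and Extracting $(k,\ell)$-Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed integers $k,\ell$ with $0\le\ell<3k$, we consider the problem of testing a graph for $(k,\ell)$-sparsity. De\'ak and Madarasi solved it in $O(n^{1+o(1)})$ time for $\ell<2k$ and for $\ell=2k\le 6$. Their bounds in the remaining cases are $O(n^2)$ or $O(n^2\log n)$.

We give a deterministic $O(n^{1+o(1)})$-time algorithm for the whole range $0\le\ell<3k$. It needs one bounded-indegree orientation and $O(n\log^3n)$ further time, so it also has a purely combinatorial $O(n\sqrt n)$ implementation. It returns a violating set if there is one, and it checks Maxwell's count in any fixed dimension within the same bounds.

For $\ell<2k$, we extend the almost-linear bound from recognition to optimization. In a graph with $m$ edges, we find a maximum-weight $(k,\ell)$-sparse subgraph, the $(k,\ell)$-components, and all redundant edges in deterministic $O((n+m)^{1+o(1)})$ time. In particular, generic rigidity and global rigidity in the plane can be decided in almost-linear time, where the earlier algorithms take $O(n^2)$ time.
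\end{abstract}

\section{Introduction}

Let $k\ge1$ and $\ell\ge0$ be fixed integers. For a graph $G=(V,E)$ and a set $X\subseteq V$, let $E[X]$ be the set of edges induced by $X$, and put
\[
i_E(X)=|E[X]|,\qquad f_E(X)=k|X|-i_E(X).
\]
We drop the subscript when the edge set is clear. Given a threshold $r\ge1$, we call $X$ \emph{violating} if $|X|\ge r$ and $f(X)<\ell$. The graph is \emph{$(k,\ell)$-sparse}, or just \emph{sparse}, if it has no violating set. The usual conventions are as follows.
\begin{itemize}
\item If $\ell\le k$, then $r=1$, and loops and parallel edges are allowed.
\item If $k<\ell<2k$, then $r=2$, and graphs are loopless.
\item If $2k\le\ell<3k$, then $r=3$, and graphs are simple.
\end{itemize}
The first two cases form the \emph{classical range}, and the third is the \emph{extended range}. We also consider the \emph{Maxwell count} in dimension $d$, given by $(k,\ell,r)=(d,\binom{d+1}2,d)$ on simple graphs. A \emph{block} of a sparse graph is a set $X$ with $|X|\ge r$ and $f(X)=\ell$. The maximal blocks are its \emph{components}, and the graph is \emph{tight} if $V$ is a block.

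\smallskip
In the classical range, sparsity defines a matroid on the edges~\cite{lorea,leestreinu}. For $\ell=k$, this is the union of $k$ graphic matroids. For $(k,\ell)=(2,3)$, it is the generic rigidity matroid of the plane~\cite{geiringer,laman}. In higher dimensions, the Maxwell count is the basic necessary condition for independence in the rigidity matroid.

\smallskip
We study two problems. The \emph{recognition problem} is to find a violating set or report that none exists. The \emph{optimization problem}, posed in the classical range, is to find a sparse subgraph of maximum size or maximum weight. The input has $n$ vertices and $m$ edges, and we write $\mu=n+m$. For recognition we assume $m\le kn$, since otherwise $V$ is violating. All our algorithms are deterministic. For $\ell<3k$, the constants hidden in our bounds are polynomial in $k$.

\subsection{Historical algorithms}

Both problems are traditionally solved by the pebble game~\cite{jacobs,berg,leestreinu}. It inserts the edges one at a time and may search the whole graph at each insertion, which leads to quadratic time in the classical range.

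\paragraph{Recognition in the classical range.}
Gabow and Westermann~\cite{gw} obtained subquadratic bounds for $\ell\le k+1$. De\'ak and Madarasi~\cite{dm} achieved $O(n^{1+o(1)})$ for all $\ell<2k$, and $O(n\sqrt n)$ by purely combinatorial means. They orient the graph, express violating sets as small rooted cuts, and apply centroid decomposition to the forests of a forest decomposition.

\paragraph{Outside the classical range.}
The same paper reaches these bounds for $\ell=2k$ with $k\le3$. In the other cases it gives $O(n^2)$ for $\ell\le2k+2$ and $O(n^2\log n)$ for $\ell>2k+2$. There are two obstacles. For $\ell=2k$, the method needs $k$-arc-connectivity from a root to a set of terminals. This is obtained from the $k$-edge-connected components of a digraph, for which linear time is known only when $k\le3$; see~\cite{georgiadis} for recent progress. For $\ell>2k$, a violating set need not be connected in any of the forests. The Maxwell count in a fixed dimension can be checked in polynomial time by network flows~\cite{guler}.

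\paragraph{Optimization.}
For $\ell\le k$, matroid union algorithms apply~\cite{gw}, and Arkhipov and Kolmogorov~\cite{ak} solved the unweighted problem for $\ell=k$ in almost-linear time. For $k<\ell<2k$, the best bound we know of is $O(n^2+m)$, both without weights~\cite{leestreinu} and with weights~\cite{dmweighted}. In particular, testing an arbitrary simple graph for rigidity or redundant rigidity in the plane takes $O(n^2)$ time~\cite{gw,hendrickson,berg}. Fast recognition settles rigidity only when $m\le 2n-3$.

\subsection{Our contribution}

Theorem~\ref{thm:recognition} solves the recognition problem in $O(n^{1+o(1)})$ time for every $\ell<3k$ and for the Maxwell count in every fixed dimension. We search for violating sets one size scale at a time. For scale $\nu$, we compute $O(n/\nu)$ \emph{seeds} such that every minimal violating set with more than $\nu/2$ vertices contains one of them. We then examine each seed by a local search whose time is nearly linear in $\nu$.

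This scheme is known from connectivity algorithms, where the seeds are sampled at random~\cite{nsy,forster}. Chechik et al.~\cite{chechik} gave a deterministic local search with exponential dependence on the cut size, and Forster et al.~\cite{forster} gave a randomized one with polynomial dependence. We construct the seeds deterministically, using the fact that minimal violating sets are almost strongly connected. Our local search is both deterministic and polynomial in the cut size. It uses multiplicative length updates in the manner of Garg and K\"onemann~\cite{garg}.

In the classical range, the same search removes all dependencies from an oriented graph. This leads to almost-linear algorithms for a maximum-size sparse subgraph and its components (Theorem~\ref{thm:basis}), the redundant edges (Theorem~\ref{thm:redundant}), and a maximum-weight sparse subgraph (Theorem~\ref{thm:weighted}). Several earlier ideas enter here. The alternation of flows with the removal of dependent edges follows~\cite{ak}, and the use of centroids follows~\cite{dm}. The weighted algorithm halves the sorted edge list, as in~\cite{tarjan,spencer}, and replaces rigid parts by smaller ones, a familiar device in rigidity algorithms~\cite{moukarzel}.

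\paragraph{Summary of running times.}
Table~\ref{tab:summary} lists the improvements. For recognition with $\ell<2k$, we match the bounds of~\cite{dm}. The bounds in the last three rows improve on the old ones whenever $m=O(n^{2-\gamma})$ for a fixed $\gamma>0$.

\begin{table}[ht]
\centering\small
\caption{Old and new running-time bounds, with $\mu=n+m$.}
\label{tab:summary}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
Problem & Old bound & New bound & Combinatorial\\
\midrule
Recognition, $\ell=2k$, $k>3$ & $O(n^2)$, see~\cite{dm} & $O(n^{1+o(1)})$ & $O(n\sqrt n)$\\
Recognition, $2k<\ell<3k$ & $O(n^2)$ or $O(n^2\log n)$~\cite{dm} & $O(n^{1+o(1)})$ & $O(n\sqrt n)$\\
Maxwell count, $d\ge4$ & polynomial, see~\cite{guler} & $O(n^{1+o(1)})$ & $O(n\sqrt n)$\\
\midrule
Maximum size, $k<\ell<2k$ & $O(n^2+m)$~\cite{leestreinu} & $O(\mu^{1+o(1)})$ & $O(\mu^{3/2}\log\mu)$\\
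Maximum weight, $k<\ell<2k$ & $O(n^2+m)$~\cite{dmweighted} & $O(\mu^{1+o(1)})$ & $O(\mu^{3/2}\log^2\mu)$\\
(Global) rigidity in the plane & $O(n^2)$~\cite{hendrickson,berg} & $O(\mu^{1+o(1)})$ & $O(\mu^{3/2}\log\mu)$\\
\bottomrule
\end{tabular}
\end{table}

\section{Structural and algorithmic preliminaries}

\subsection{Running-time primitives}

In a digraph $D$, the number of arcs entering a vertex set $X$ is denoted by $\varrho_D(X)$. The \emph{indegree} of a vertex is the number of arcs with that head, including loops. A digraph is \emph{$k$-indegree-bounded} if no indegree exceeds $k$. We store every arc at its head, so an induced subgraph $D[X]$ of such a digraph can be built in $O(|X|)$ time. A digraph with root $s$ is \emph{rooted $\eta$-arc-connected} if at least $\eta$ arcs enter each nonempty set avoiding $s$. In running times, $\log x$ stands for $\log_2(x+2)$.

\spec{MaxFlow}
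{A network with integer capacities, whose size and total capacity are $O(\mu)$.}
{An integral maximum flow and a minimum cut.}
{We denote the time bound by $T_{MF}(\mu)$. It is $O(\mu^{1+o(1)})$ by~\cite{brand}, and $O(\mu^{3/2})$ with the purely combinatorial algorithm of Dinic~\cite{dinic,eventarjan}. In both cases we choose the bound so that $T_{MF}(\mu)/\mu$ is nondecreasing and $T_{MF}(2\mu)=O(T_{MF}(\mu))$. Networks of total size $O(\mu)$ then take $O(T_{MF}(\mu))$ time together.}

\spec{BoundedOri}
{A graph with $n$ vertices and $O(n)$ edges.}
{A $k$-indegree-bounded orientation, or a set $X$ with $f(X)<0$. Exactly one of the two exists~\cite{hakimi}.}
{One call to \textsc{MaxFlow} on the following \emph{orientation network} suffices~\cite[Section~2.1]{dm}. Each edge $e$ has a node $z_e$, with a unit arc from the source to $z_e$ and unit arcs from $z_e$ to the ends of $e$. Each vertex has an arc of capacity $k$ to the sink. Integral flows correspond to $k$-indegree-bounded orientations of subsets of the edges.}

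\spec{RootedTrees}
{A rooted $\eta$-arc-connected digraph with $n$ vertices and $O(n)$ arcs, where $\eta\ge1$ is fixed.}
{Arc-disjoint sets $T_1,\dots,T_\eta$, each a spanning tree in the undirected sense, whose union has indegree $0$ at the root and $\eta$ at every other vertex.}
{Such trees exist by a theorem of Edmonds, and Gabow's algorithm~\cite{gabow} finds them in $O(n\log n)$ time.}

\spec{SplitForest}
{A forest with at most $n$ vertices and an integer $L\ge1$.}
{A set of at most $n/L$ vertices that meets every subtree with at least $L$ vertices.}
{Root the trees and process the vertices from the leaves upward. If the remaining subtree of the current vertex has at least $L$ vertices, select the vertex and discard that subtree. Each selection discards at least $L$ vertices, and every connected set of unselected vertices has fewer than $L$ elements. The time is $O(n)$.}

\subsection{Structural preliminaries}

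Let $D$ be a $k$-indegree-bounded orientation of $G$. As in~\cite{dm}, we add a root $s$, together with as many arcs from $s$ to each $v\in V$ as are needed to raise the indegree of $v$ to $k$. Call the result $D^+$. Exactly $k|X|$ arcs of $D^+$ have their head in $X\subseteq V$, and $i(X)$ of them also have their tail in $X$. Hence
\begin{equation}\label{eq:cut}
\varrho_{D^+}(X)=f(X)\qquad\text{for all }X\subseteq V.
\end{equation}
In particular, $f$ is submodular. Throughout, \emph{minimal} means inclusion-wise minimal.

\begin{definition}
Let $X$ be a minimal violating set. A vertex $v\in X$ is \emph{deep} if at least $r$ vertices, counting $v$ itself, can reach $v$ in $D[X]$.
\end{definition}

\begin{lemma}\label{lem:deep}
Suppose that $\ell\le3k-2$, or that the parameters are those of a Maxwell count. Let $X$ be a minimal violating set, and let $K$ be the set of its deep vertices. Then $K\ne\emptyset$, the digraph $D[K]$ is strongly connected, and $|X\setminus K|\le r-1$.
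\end{lemma}

\begin{proof}
We first show that $K\neq\emptyset$. If $r=1$, every vertex is deep. If $r=2$, then $f(X)<2k$, so $X$ induces an edge, and the head of this edge is deep.

In the other cases, $G$ is simple and $r\le k+2$. Choose $v$ in a strong component of $D[X]$ that no arc of $D[X]$ leaves. Every neighbour of $v$ in $X$ reaches $v$, because the out-neighbours lie in the same strong component. If $|X|>r$, then minimality gives $f(X-v)\ge\ell>f(X)$. Thus $v$ has at least $k+1$ neighbours in $X$ and is deep. If $|X|=r=3$ and $\ell\le3k-2$, then $i(X)>2$, so $X$ induces a triangle and $v$ is again deep. For a Maxwell count, $|X|=r=d$ is impossible, since it would give $f(X)\ge d^2-\binom d2=\ell$.

Call $Y\subseteq X$ \emph{closed} if no arc goes from $X\setminus Y$ to $Y$. Every arc of $D^+$ entering a closed set $Y$ also enters $X$, so $f(Y)\le f(X)$ by~\eqref{eq:cut}. By minimality, a closed set either equals $X$ or has fewer than $r$ vertices.

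Every vertex reachable in $D[X]$ from a deep vertex is deep. Hence $X\setminus K$ is closed, and $|X\setminus K|<r$. For $v\in K$, the vertices reaching $v$ form a closed set of size at least $r$, which must be $X$. So every $u\in K$ has a path to $v$ in $D[X]$, and all vertices of this path are deep.
\end{proof}

\begin{note}\label{note:matching}
The omitted value $\ell=3k-1$ is trivial. Two edges with a common end span a violating set of size three. If the edges form a matching, then $f(X)\ge k|X|-\lfloor|X|/2\rfloor\ge3k-1$ whenever $|X|\ge3$.
\end{note}

\section{Recognition algorithms}

Until Theorem~\ref{thm:recognition}, we assume that $\ell\ge1$, that the parameters are as in Lemma~\ref{lem:deep}, and that a $k$-indegree-bounded orientation $D$ is given.

\subsection{Choosing the seeds}

Few arcs enter a minimal violating set, so a suitable branching of $D$ cuts it into few subtrees. \textsc{SplitForest} therefore hits the set if it is large. The vertex that is hit need not be deep, but this can go wrong at most $r-1$ times.

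\begin{algorithm}[H]
\caption{Seeds}\label{alg:seeds}
\begin{algorithmic}[1]
\Input A $k$-indegree-bounded digraph $D$ and an integer $\nu\ge1$.
\Output A family of $r$-element vertex sets.
\Procedure{Seeds}{$D,\nu$}
\State $Z\gets\emptyset$, \ $L\gets\lceil\nu/(2r(\ell+r))\rceil$
\For{$j\gets1,\dots,r$}
\State choose one root in each strong component of $D-Z$ that no arc of $D-Z$ enters
\State $F\gets$ a spanning forest of $D-Z$ directed away from these roots
\State $Z\gets Z\cup{}$\Call{SplitForest}{$F,L$}
\EndFor
\State \Return all $r$-sets $\{v_1,\dots,v_r\}$ with $v_1\in Z$ in which each later $v_j$ has an arc to an earlier one
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:seeds}
Algorithm~\ref{alg:seeds} runs in $O(n)$ time and returns $O(n/\nu)$ sets. Every minimal violating set with more than $\nu/2$ vertices contains one of them.
\end{proposition}

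\begin{proof}
Each iteration takes linear time. At the end, $|Z|\le rn/L$, and each vertex of $Z$ gives at most $(r-1)!\,k^{r-1}$ sets. This proves the first sentence.

Let $X$ be a minimal violating set with $|X|>\nu/2$, and let $K$ be its set of deep vertices. By Lemma~\ref{lem:deep}, $|X|\le|K|+r-1\le r|K|$, so $|K|>\nu/(2r)$.

Consider an iteration that starts with $Z\cap K=\emptyset$. The top vertex of each tree of $F[X\setminus Z]$ is a root of $F$ or the head of an arc entering $X$. There are at most $\ell-1$ such arcs. The set $K$ lies in one strong component of $D-Z$, so it contains at most one root, while $X\setminus K$ contains at most $r-1$. Thus $F[X\setminus Z]$ has fewer than $\ell+r$ trees. They cover $K$, so one of them has at least $L$ vertices. The iteration therefore adds a new vertex of $X$ to $Z$.

Since $|X\setminus K|\le r-1$, the final set $Z$ contains a deep vertex $z$. The first $r$ vertices found by a backward search from $z$ in $D[X]$ form one of the returned sets.
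\end{proof}

\subsection{Local search}

Suppose that a seed $P$ lies in a violating set $X$ with $|X|\le\nu$. We repeatedly route paths to $P$ from the $4\ell\nu$ nearest vertices and lengthen the arcs that they use. Most of these paths start outside $X$, so the few arcs entering $X$ become long. Eventually, some distance ball around $P$ is violating. Put
\[
\varepsilon=\frac1{4\ell},\qquad N=4\ell\nu,\qquad w_0=16\ell^3,
\]
and fix a positive integer $\tau=O(\ell^3\log(kN))$ such that
\begin{equation}\label{eq:tau}
\tau>16\ell^3\ln(kN\tau).
\end{equation}

\begin{algorithm}[H]
\caption{Local Violation}\label{alg:local}
\begin{algorithmic}[1]
\Input A $k$-indegree-bounded digraph $D$, an $r$-element set $P\subseteq V$, and an integer $\nu\ge1$.
\Output A violating set or $\varnothing$.
\Procedure{LocalViolation}{$D,P,\nu$}
\State \textbf{if} $r>\nu$ \textbf{then return} $\varnothing$
\State let every arc $a$ of $D^+$ have length $w(a)=w_0$
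\For{$t\gets1,\dots,\tau$}
\State run Dijkstra's algorithm backward from $P$ in $D^+$, halting once $s$ or an $N$th vertex is settled
\State $v_1,\dots,v_q\gets$ the settled vertices, in order
\If{some $Y=\{v_1,\dots,v_j\}$ satisfies $P\subseteq Y\subseteq V$ and $\varrho_{D^+}(Y)<\ell$}
\State \Return $Y$
\EndIf
\If{$v_q=s$}
\State take $N$ copies of the shortest path found from $s$ to $P$
\Else
\State take the shortest path found from each of $v_1,\dots,v_N$ to $P$
\EndIf
\State $x_t(a)\gets$ the fraction of these $N$ paths that use $a$, for each arc $a$
\State $w(a)\gets\lceil(1+\varepsilon x_t(a))w(a)\rceil$, for each arc $a$ with $x_t(a)>0$
\EndFor
\State \Return $\varnothing$
\EndProcedure
\end{algorithmic}
\end{algorithm}

If Dijkstra's algorithm runs out of vertices without settling $s$, then no arc enters the settled set, and a set is returned. Hence the $N$ paths are well defined.

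\paragraph{Implementation details for \textnormal{\textsc{LocalViolation}}.}
A round inspects only the at most $kN$ arcs whose heads are settled. Each such arc enters $\{v_1,\dots,v_j\}$ for an interval of indices $j$, so prefix sums give all the cut values. The numbers $Nx_t(a)$ are read from the shortest-path forest. The array of lengths is initialized once, and each call restores the entries it has changed.

\begin{proposition}\label{prop:local}
Algorithm~\ref{alg:local} runs in $O(\nu\log^2\nu)$ time. Any set it returns is violating and has at most $4\ell\nu$ vertices. It returns a set whenever $P$ lies in a violating set with at most $\nu$ vertices.
\end{proposition}

\begin{proof}
A returned set contains $P$ and has at most $N$ vertices, and it is violating by~\eqref{eq:cut}.

Let $A^*$ be the set of arcs whose head is settled at some point of the call, so $|A^*|\le kN\tau$. Let $W_t$ be the total length of $A^*$ after $t$ rounds. Consider a round $t$ in which no set is returned. Let $\dist(v)$ be the distance from $v$ to $P$ in this round, and let $\delta=\dist(v_q)$. For $0\le\theta<\delta$, the set $Y_\theta=\{v:\dist(v)\le\theta\}$ is a prefix of $v_1,\dots,v_q$ that contains $P$ and avoids $s$. So at least $\ell$ arcs enter it, and all of them belong to $A^*$. An arc $a=uv$ enters $Y_\theta$ only if $\dist(v)\le\theta<\dist(u)\le\dist(v)+w(a)$. Integrating over $\theta$ gives $\ell\delta\le W_{t-1}$.

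Each of the $N$ paths has length at most $\delta$, so $\sum_ax_t(a)w(a)\le W_{t-1}/\ell$. Rounding adds at most $|A^*|\le W_{t-1}/w_0$ to the total length. Therefore $W_t\le(1+\varepsilon/\ell+1/w_0)W_{t-1}$, and
\begin{equation}\label{eq:upper}
\ln\frac{W_t}{w_0}\le\ln(kN\tau)+t\Bigl(\frac\varepsilon\ell+\frac1{16\ell^3}\Bigr).
\end{equation}
In particular, all lengths have $O(\ell\log(kN))$ bits. Each round takes $O(\nu\log\nu)$ time, which gives the time bound.

Now let $X\supseteq P$ be violating with $|X|\le\nu=\varepsilon N$, and suppose that no set is returned. In every round, at least $(1-\varepsilon)N$ of the paths start outside $X$. Each of them uses one of the at most $\ell-1$ arcs entering $X$. Hence $\ell\ge2$, and some arc $a\in A^*$ satisfies $\sum_tx_t(a)\ge\tau(1-\varepsilon)/(\ell-1)$. We have $\ln(1+\varepsilon x)\ge\varepsilon(1-\varepsilon)x$ for $0\le x\le1$, and
\[
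\frac{(1-\varepsilon)^2}{\ell-1}\ge\frac{1-1/(2\ell)}{\ell-1}\ge\frac1\ell+\frac1{2\ell^2}.
\]
So the final length of $a$ satisfies
\[
\ln\frac{w(a)}{w_0}\ge\tau\varepsilon\,\frac{(1-\varepsilon)^2}{\ell-1}\ge\tau\Bigl(\frac\varepsilon\ell+\frac1{8\ell^3}\Bigr).
\]
Since $w(a)\le W_\tau$, comparison with~\eqref{eq:upper} gives $\tau\le16\ell^3\ln(kN\tau)$, contrary to~\eqref{eq:tau}.
\end{proof}

\subsection{The range $\ell<3k$ and the Maxwell count}

It remains to run the local search from every seed at every scale.

\begin{algorithm}[H]
\caption{Check Sparsity Given an Orientation}\label{alg:check}
\begin{algorithmic}[1]
\Input A $k$-indegree-bounded orientation $D$ of $G$.
\Output A violating set of $G$, or $\varnothing$ if $G$ is sparse.
\Procedure{CheckOriented}{$D$}
\For{$\nu\gets1,2,4,\dots,2^{\lceil\log_2n\rceil}$}
\For{$P\in{}$\Call{Seeds}{$D,\nu$}}
\State $Y\gets$ \Call{LocalViolation}{$D,P,\nu$}
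\State \textbf{if} $Y\ne\varnothing$ \textbf{then return} $Y$
\EndFor
\EndFor
\State \Return $\varnothing$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:check}
Algorithm~\ref{alg:check} is correct and runs in $O(n\log^3n)$ time.
\end{proposition}

\begin{proof}
Every returned set is violating. Conversely, let $X$ be a minimal violating set, and take the scale with $\nu/2<|X|\le\nu$. By Proposition~\ref{prop:seeds}, $X$ contains a seed of this scale. By Proposition~\ref{prop:local}, the search from that seed returns a set. Each of the $O(\log n)$ scales costs $O(n+(n/\nu)\cdot\nu\log^2n)$ time.
\end{proof}

\begin{theorem}\label{thm:recognition}
For fixed $0\le\ell<3k$, and for the Maxwell count in any fixed dimension, one can find a violating set or conclude that the graph is sparse in time
\[
O(T_{MF}(n)+n\log^3n)\subseteq O(n^{1+o(1)}).
\]
A purely combinatorial implementation takes $O(n\sqrt n)$ time.
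\end{theorem}

\begin{proof}
Note~\ref{note:matching} handles $\ell=3k-1$. Otherwise, call \textsc{BoundedOri}. Suppose that it returns $X$ with $i(X)>k|X|$. Then $|X|\ge1$ in general, $|X|\ge2$ in a loopless graph, and $|X|\ge2k+2$ in a simple graph. So $|X|\ge r$, and $X$ is violating. Suppose instead that it returns an orientation. If $\ell=0$, the graph is sparse. If $\ell\ge1$, apply Proposition~\ref{prop:check}.
\end{proof}

\begin{note}
An almost-linear algorithm for all triples $(k,\ell,r)$ would also detect triangles in almost-linear time. Take $(k,\ell,r)=(5,25,6)$, and subdivide every edge of a simple graph once. A set with $|X|\ge7$ then induces at most $2|X|-4$ edges, so $f(X)\ge25$. A set of six vertices is violating exactly when it induces a $6$-cycle, which is a subdivided triangle.
\end{note}

\section{Optimization algorithms}

In this section, $0\le\ell<2k$, so $r\in\{1,2\}$ and every edge has at least $r$ distinct ends. We identify a graph on $V$ with its edge set. The words \emph{basis}, \emph{circuit} and \emph{span}, and the rank function $\rk$, refer to the matroid of sparse edge sets.

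\subsection{Components}

The following facts are standard; see~\cite{leestreinu}. We include the short proofs.

\begin{lemma}\label{lem:blocks}
Let $B$ be a sparse edge set, and let $\mathcal C$ be the family of its components.
\begin{enumerate}[label=(\roman*)]
\item If two blocks share at least $r$ vertices, then their union and intersection are blocks. Hence two components share fewer than $r$ vertices, and no edge is induced by both.
\item $\sum_{C\in\mathcal C}|C|\le2kn$.
\item An edge $e\notin B$ is spanned by $B$ if and only if a block contains its ends. In that case there is a unique minimal such block $X_e$, and the circuit in $B+e$ is $B[X_e]+e$.
\item Let $B$ be a basis of $E$, and let $E_0$ be the set of edges of $E$ induced by no member of $\mathcal C$. Then
\begin{equation}\label{eq:rank}
\rk(E)=|E_0|+\sum_{C\in\mathcal C}(k|C|-\ell).
\end{equation}
Every basis of $E$ has the same components, and each circuit of $E$ is induced by one of them.
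\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $2\ell\le f_B(X\cap Y)+f_B(X\cup Y)\le f_B(X)+f_B(Y)=2\ell$.

For (ii), the components are disjoint if $r=1$. If $r=2$, then $i_B(C)=k|C|-\ell\ge|C|/2$ for each component, and $|B|\le kn$.

For (iii), the violating sets of $B+e$ are the blocks of $B$ that contain the ends of $e$, and each has exactly one edge too many. Their intersection $X_e$ is a block by (i). For $b\in B$, the set $B+e-b$ is sparse exactly when all of them induce $b$.

For (iv), part (iii) gives $E_0\subseteq B$, and~\eqref{eq:rank} follows. Any other basis $B'$ satisfies $|B'|\le|E_0|+\sum_Ci_{B'}(C)$. By~\eqref{eq:rank}, each $C\in\mathcal C$ must be a block of $B'$. By symmetry, the two bases have the same components. Finally, every circuit lies in $B'+e$ for some basis $B'$ and edge $e$, so (iii) applies.
\end{proof}

We call the components of any basis of $E$ the \emph{components of $E$}. To compute them, we place every block in one of a few regions. The next lemma is the centroid argument of~\cite[Section~3.2]{dm}, stated for rooted digraphs so that we can apply it twice.

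\begin{lemma}\label{lem:centroid}
Let a rooted $\eta$-arc-connected digraph with root $s$ have $n$ vertices and $O(n)$ arcs, where $\eta\ge1$ is fixed. In $O(n\log n)$ time, we can list pairs $(c,R)$ with $c\in R$ and $s\notin R$ such that
\begin{enumerate}[label=(\roman*)]
\item each vertex lies in $O(\log n)$ of the sets $R$;
\item each nonempty set $X$ with $s\notin X$ and $\varrho(X)<2\eta$ satisfies $c\in X\subseteq R$ for some pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute $T_1,\dots,T_\eta$ by \textsc{RootedTrees}. For each tree of each forest $T_i-s$, list its vertex set $R$ together with a centroid $c$, that is, a vertex whose deletion leaves subtrees with at most $|R|/2$ vertices. Then recurse on these subtrees. This gives (i) and the time bound.

For $X$ as in (ii), the trees together have at least $\eta|X|-\varrho(X)>\eta(|X|-2)$ arcs inside $X$. So some $T_i[X]$ is connected. In the recursion for $T_i-s$, the set $X$ stays within one subtree until one of its vertices is chosen as the centroid.
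\end{proof}

\begin{lemma}\label{lem:regions}
Let $D$ be a $k$-indegree-bounded orientation of a sparse set $B$. In $O(n\log^2n)$ time, we can list \emph{regions} $(P,R)$ with $P\subseteq R\subseteq V$ such that
\begin{enumerate}[label=(\roman*)]
\item $|P|=r$ if $\ell>0$, and $P=\emptyset$ if $\ell=0$;
\item every block $X$ satisfies $P\subseteq X\subseteq R$ for some region;
\item each $R$ has a nonempty subset $R^\circ$ with $|R\setminus R^\circ|<r$, and each vertex lies in $O(\log^2n)$ of the sets $R^\circ$.
\end{enumerate}
In particular, $\sum|R|=O(n\log^2n)$.
\end{lemma}

\begin{proof}
For $\ell=0$, take the single region $(\emptyset,V)$. For $0<\ell\le k$, the digraph $D^+$ is rooted $\ell$-arc-connected by~\eqref{eq:cut}, and we take $(\{c\},R)$ for each pair of Lemma~\ref{lem:centroid}. In both cases, $R^\circ=R$.

Let $k<\ell<2k$. Now $D^+$ is rooted $k$-arc-connected, and $\ell<2k$ arcs enter each block. Apply Lemma~\ref{lem:centroid} with $\eta=k$, and consider a resulting pair $(c,U)$ with $|U|\ge2$. Find $k$ arc-disjoint $s$--$c$ paths in $D[U]^+$, and reverse their arcs in $D[U]$. This takes $O(|U|)$ time and gives a $k$-indegree-bounded orientation $D_0$ of $B[U]$ in which $c$ has indegree $0$. For $D'=D_0^+-c$ and nonempty $Y\subseteq U-c$, equation~\eqref{eq:cut} gives
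\[
\varrho_{D'}(Y)=f_B(Y+c)-k\ge\ell-k,
\]
with equality when $Y+c$ is a block. Apply Lemma~\ref{lem:centroid} to $D'$ with $\eta=\ell-k$. For each resulting pair $(c',U')$, list the region $(\{c,c'\},U'+c)$ with $R^\circ=U'$.

A block $X$ satisfies $c\in X\subseteq U$ for some first pair, and then $c'\in X-c\subseteq U'$ for some second pair. Each application of Lemma~\ref{lem:centroid} contributes one logarithmic factor to (iii) and to the time.
\end{proof}

For a region $(P,R)$, there are at least $\ell$ arc-disjoint paths from $s$ to $P$ in $D[R]^+$, by~\eqref{eq:cut} and Menger's theorem. Let $D_{P,R}$ be obtained from $D[R]^+$ by reversing $\ell$ such paths. It can be built in $O(|R|)$ time, and
\begin{equation}\label{eq:residual}
\varrho_{D_{P,R}}(X)=f_B(X)-\ell\qquad\text{whenever }P\subseteq X\subseteq R.
\end{equation}

\begin{proposition}\label{prop:components}
Given a $k$-indegree-bounded orientation of a sparse set $B$, we can list its components in $O(n\log^2n)$ time. Afterwards, for any edge, we can find the component containing its ends, or report that there is none, in constant time.
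\end{proposition}

\begin{proof}
For each region, let $X\subseteq R$ be the set of vertices not reachable from $s$ in $D_{P,R}$. List $X$ if it is nonempty and contains $P$. By~\eqref{eq:residual}, this lists the largest block between $P$ and $R$ whenever there is such a block. By Lemma~\ref{lem:regions}, every component is listed, and the time is $O(n\log^2n)$.

If $r=1$, label each vertex with the largest listed block containing it, if any. If $r=2$, label each arc with the largest listed block inducing it, if any. Ties occur only between copies of the same set, and we prefer the first copy. By Lemma~\ref{lem:blocks}(i), the labels are exactly the components.

For $r=1$, a query compares two labels. Let $r=2$. Since $i_B(C)>k(|C|-2)$, a component $C$ has at most one vertex that is not the head of an arc labelled $C$. We store this vertex with $C$. Membership of a vertex in $C$ can then be tested by inspecting its at most $k$ incoming arcs. If $C$ contains two given vertices, then one of them has an incoming arc labelled $C$. So only $2k$ candidates need to be tested.
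\end{proof}

\subsection{Maximum-size sparse subgraphs}

We first find a basis of an edge set $H$ that has a $k$-indegree-bounded orientation. For $\ell=0$, the set $H$ is already sparse. For $\ell\ge1$, we run the recognition algorithm and delete an edge of a circuit whenever it finds a violating set. Deletions are expensive at large scales, but they are also rare there.

\begin{algorithm}[H]
\caption{Prune}\label{alg:prune}
\begin{algorithmic}[1]
\Input An edge set $H$ with a $k$-indegree-bounded orientation $D$.
\Output A basis of $H$, with the inherited orientation.
\Procedure{Prune}{$H,D$}
\State \textbf{if} $\ell=0$ \textbf{then return} $(H,D)$
\For{$\nu\gets1,2,4,\dots,2^{\lceil\log_2n\rceil}$}
\State $\mathcal P\gets$ \Call{Seeds}{$D,\nu$}
\For{$P\in\mathcal P$}
\While{\Call{LocalViolation}{$D,P,\nu$} returns a set $Y$}
\State order $H[Y]$ arbitrarily, and find its shortest non-sparse prefix by binary search
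\State delete the last edge of this prefix from $H$ and $D$
\EndWhile
\EndFor
\EndFor
\State \Return $(H,D)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Implementation details for \textnormal{\textsc{Prune}}.}
Each test of the binary search is a call to \textsc{CheckOriented} on a subgraph of $D[Y]$. Deleting an arc $uv$ from $D$ replaces it by an arc $sv$ in $D^+$.

\begin{proposition}\label{prop:prune}
Algorithm~\ref{alg:prune} is correct and runs in $O(n\log^5n)$ time.
\end{proposition}

\begin{proof}
Each deleted edge lies in a circuit of the current set, so the rank never changes.

We show by induction that after scale $\nu$, no violating set has at most $\nu$ vertices. At the start of the scale, every violating set has more than $\nu/2$ vertices. Suppose that $X$ is violating at the end of the scale and $|X|\le\nu$. Deletions only increase $f$, so $X$ was violating throughout. At the start, it contained a minimal violating set, and hence a seed $P\in\mathcal P$. By Proposition~\ref{prop:local}, the loop for $P$ could not have ended. This proves the claim, so the output is a basis.

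We next count the deletions at scale $\nu$. Let $H$ be the edge set at the start of the scale, and let $\mathcal C$ be its family of components. By~\eqref{eq:rank}, the number of deletions is at most
\[
|H|-\rk(H)=\sum_{C\in\mathcal C}\bigl(\ell-f_H(C)\bigr).
\]
Each term is at most $\ell$, because $f_H\ge0$ by~\eqref{eq:cut}. A term is positive only if $C$ is violating, and then $|C|>\nu/2$. By Lemma~\ref{lem:blocks}(ii), there are at most $4k\ell n/\nu$ deletions.

Thus the scale makes $O(n/\nu)$ local searches and $O(n/\nu)$ binary searches. Since $|Y|\le4\ell\nu$, each binary search takes $O(\nu\log^4n)$ time by Proposition~\ref{prop:check}. Summing over the scales gives the bound.
\end{proof}

For an arbitrary graph, we alternate between adding edges by a flow computation and pruning.

\begin{algorithm}[H]
\caption{Maximum-Size Sparse Subgraph}\label{alg:basis}
\begin{algorithmic}[1]
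\Input A graph $G=(V,E)$.
\Output A basis of $E$, with a $k$-indegree-bounded orientation.
\Procedure{Basis}{$V,E$}
\State $B\gets\emptyset$, \ $D\gets(V,\emptyset)$
\While{the set $E'$ of edges not spanned by $B$ is nonempty}
\State $A\gets$ a largest subset of $E'$ such that $B\cup A$ has a $k$-indegree-bounded orientation $D'$
\State $(B,D)\gets$ \Call{Prune}{$B\cup A,D'$}
\EndWhile
\State \Return $(B,D)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Implementation details for \textnormal{\textsc{Basis}}.}
Proposition~\ref{prop:components} and Lemma~\ref{lem:blocks}(iii) give $E'$. To find $A$, take the orientation network of $B\cup E'$ with the flow that represents $D$. Delete the arcs entering the source from its residual network, and call \textsc{MaxFlow} on the rest. The combined flow is a maximum flow that still uses every edge of $B$.

\begin{theorem}\label{thm:basis}
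For fixed $0\le\ell<2k$, Algorithm~\ref{alg:basis} finds a maximum-size sparse subgraph. This subgraph and its components are obtained in time
\[
O(T_{MF}(\mu)\log n+n\log^6n)\subseteq O(\mu^{1+o(1)}).
\]
\end{theorem}

\begin{proof}
The set $B$ is always sparse, and it spans $E$ when the loop ends. It remains to show that there are $O(\log n)$ iterations, since the bound then follows from Propositions~\ref{prop:components} and~\ref{prop:prune}.

Consider an iteration that replaces $B$ by $B'$. A basis of $E$ containing $B$ lies in $B\cup E'$ and has a $k$-indegree-bounded orientation. Hence $|A|\ge\rk(E)-|B|$.

Let $\mathcal C$ be the family of components of $B\cup A$, and let $A_0$ be the set of edges of $A$ induced by no member of $\mathcal C$. Put $g_C=f_B(C)-\ell\ge0$. By~\eqref{eq:rank},
\[
|B'|-|B|=|A_0|+\sum_{C\in\mathcal C}g_C.
\]
If $g_C=0$, then $C$ is a block of $B$, so $i_A(C)=0$ by the definition of $E'$. If $g_C\ge1$, then $f_{B\cup A}(C)\ge0$ gives $i_A(C)\le g_C+\ell\le(\ell+1)g_C$. Consequently, $|A|\le(\ell+1)(|B'|-|B|)$, and
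\[
\rk(E)-|B'|\le\frac\ell{\ell+1}\bigl(\rk(E)-|B|\bigr).
\]
As $\rk(E)\le kn$, the number of iterations is $O(\log n)$.
\end{proof}

\subsection{Redundant edges and rigidity in the plane}

An edge is \emph{redundant} if it lies in a circuit, or equivalently, if its deletion preserves the rank.

\begin{theorem}\label{thm:redundant}
For fixed $0\le\ell<2k$, all redundant edges can be found by one call to \textsc{Basis} and $O(n\log^4n+m\log^2n)$ further time.
\end{theorem}

\begin{proof}
Let $B$ be the computed basis. All edges outside $B$ are redundant. An edge of $B$ is redundant exactly when it lies in the circuit of $B+e$ for some $e\in E\setminus B$. By Lemma~\ref{lem:blocks}(iii), we must find the union of the sets $B[X_e]$.

For each region $(P,R)$ of $B$, let $E_{P,R}$ be the set of edges $e\in E\setminus B$ with $P\subseteq X_e\subseteq R$. These sets cover $E\setminus B$ by Lemma~\ref{lem:regions}(ii). An edge $e$ belongs to $E_{P,R}$ exactly when its ends lie in a common block of $B[R]$, but in no common block of $B[R-c]$ for any $c\in P$. We apply Proposition~\ref{prop:components} to these at most three graphs, in $O(|R|\log^2n)$ time. Every edge induced by $R$ has an end in $R^\circ$, so it suffices to test the edges incident with $R^\circ$. Over all regions, this takes $O(n\log^4n+m\log^2n)$ time.

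Let $e\in E_{P,R}$. By~\eqref{eq:residual} and the minimality of $X_e$, this block consists of the vertices that reach $P$ or an end of $e$ in $D_{P,R}$. No arc enters it, so $B[X_e]$ consists of the arcs of $D_{P,R}$ with head in $X_e$. Hence, if $E_{P,R}\ne\emptyset$, one backward search from $P$ and the ends of all edges in $E_{P,R}$ finds the union of their sets $B[X_e]$. This search inspects $O(|R|)$ arcs.
\end{proof}

\begin{corollary}
Generic rigidity, redundant rigidity, and global rigidity of a simple graph in the plane can be decided in $O(\mu^{1+o(1)})$ time. A purely combinatorial implementation takes $O(\mu^{3/2}\log\mu)$ time.
\end{corollary}

\begin{proof}
We may assume $n\ge4$. Take $(k,\ell)=(2,3)$. The graph is rigid exactly when its rank is $2n-3$~\cite{geiringer,laman}, and redundantly rigid when, in addition, every edge is redundant. It is globally rigid exactly when it is redundantly rigid and $3$-connected~\cite{hendrickson,connelly,jj}. The last condition can be tested in linear time~\cite{ht}.
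\end{proof}

\subsection{Maximum-weight sparse subgraphs}

The greedy algorithm finds a maximum-weight basis by scanning the edges in order of nonincreasing weight. We compute its output by divide and conquer.

\begin{definition}
An \emph{instance} $(V,F,Q)$ consists of a sparse edge set $F$ and an ordered list $Q$ of further edges, all on $V$. Scan $Q$, and accept an edge if it forms a sparse set with $F$ and the edges accepted earlier. The set of accepted edges is the \emph{solution} of the instance.
\end{definition}

\begin{lemma}\label{lem:split}
Split $Q$ into a prefix $Q_1$ and a suffix $Q_2$. Let $B$ be a basis of $F\cup Q_1$, with family of components $\mathcal C$. The solution of $(V,F,Q)$ is the union of
\begin{enumerate}[label=(\roman*)]
\item the set of edges of $Q_1$ induced by no member of $\mathcal C$;
\item the solutions of the instances $(C,F[C],Q_1[C])$ for $C\in\mathcal C$;
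\item the solution of $(V,B,Q_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge is rejected exactly when it forms a circuit with some edges of $F$ and some earlier edges of $Q$. For an edge of $Q_1$, such a circuit is induced by a member of $\mathcal C$, by Lemma~\ref{lem:blocks}(iv). This gives (i) and (ii). Part (iii) holds because $B$ and $F\cup Q_1$ have the same span.
\end{proof}

An edge may be passed to both (ii) and (iii), so the total size could double at each level. To prevent this, we replace each component of $F$ by a tight graph of size proportional to its boundary.

\begin{lemma}\label{lem:gadget}
For any set $S$, we can build in $O(|S|+1)$ time a tight graph whose vertex set consists of $S$ and $2k-1$ new vertices.
\end{lemma}

\begin{proof}
Start with the complete graph on the new vertices. A set of $q$ of them has $f=q(2k+1-q)/2$. This is at least $2k-1$ for $2\le q\le2k-1$, and equals $2k-1$ for $q=2k-1$. Join each vertex of $S$ to $k$ distinct new vertices. Every set of at least two vertices still has $f\ge2k-1$, and the whole vertex set has $f=2k-1$. Finally, add $2k-1-\ell$ edges among the new vertices, using non-loop edges if $k\ge2$ and loops if $k=1$. The result is tight.
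\end{proof}

\begin{lemma}\label{lem:replace}
Let $(X,I)$ and $(X',I')$ be tight graphs with $S\subseteq X\subseteq V$ and $X'\cap V=S$. Let $J$ be a set of edges on $V$, none of which is induced by $X$ or has an end in $X\setminus S$. Then $(V,I\cup J)$ is sparse if and only if $((V\setminus X)\cup X',I'\cup J)$ is sparse. In that case, the components of the second graph arise from those of the first by replacing $X$ with $X'$ in the component that contains $X$.
\end{lemma}

\begin{proof}
Call a vertex set $Y$ of the first graph \emph{plain} if either $X\subseteq Y$, or $Y\cap X$ is a subset of $S$ with fewer than $r$ elements. Define plain sets of the second graph in the same way, using $X'$. Map a plain set of the first kind to $(Y\setminus X)\cup X'$, and one of the second kind to itself. This is a bijection between the plain sets of the two graphs. It preserves inclusion and the condition $|Y|\ge r$ in both directions. It also preserves $f$, which equals $\ell+k|Y\setminus X|-i_J(Y)$ for the first kind and $k|Y|-i_J(Y)$ for the second.

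Let $Y$ be a set of the first graph that is not plain, with $|Y|\ge r$ and $f(Y)\le\ell$. If $|Y\cap X|\ge r$, then $Y\cup X$ is plain, and
\[
f(Y\cup X)\le f(Y)+f(X)-f(Y\cap X)\le f(Y).
\]
Otherwise, $r=2$ and $Y\cap X=\{v\}$ with $v\notin S$. No edge induced by $Y$ is incident with $v$, so $f(Y-v)=f(Y)-k<\ell$. Moreover, $|Y|\ge3$, because $f(Y)<2k$. Thus $Y-v$ is a plain violating set.

It follows that the first graph is sparse exactly when no plain set is violating, and that its components are then its maximal plain blocks. By symmetry, the same holds for the second graph. The bijection gives both claims.
\end{proof}

\begin{definition}
The \emph{pieces} of an instance $(V,F,Q)$ are the components of $F$ and the sets of ends of those edges of $F\cup Q$ that no component of $F$ induces. Each such edge gives a separate piece. Let $p$ be the number of pieces, and let $p(v)$ be the number of pieces containing $v$. The \emph{potential} of the instance is
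\[
\Psi=p-1+\sum_{v\in V}\max\{p(v)-1,0\}.
\]
\end{definition}

\begin{algorithm}[H]
\caption{Greedy Solution}\label{alg:greedy}
\begin{algorithmic}[1]
\Input An instance $(V,F,Q)$.
\Output Its solution.
\Procedure{Greedy}{$V,F,Q$}
\State compute the components of $F$, and delete from $Q$ the edges that they induce \label{line:delete}
\State \textbf{if} $|Q|\le1$ \textbf{then return} $Q$
\For{each component $X$ of $F$}
\State replace $(X,F[X])$ by the graph of Lemma~\ref{lem:gadget} for $S=\{v\in X:p(v)\ge2\}$
\EndFor
\State delete the vertices with $p(v)=0$ \label{line:compressed}
\State split $Q$ into a prefix $Q_1$ and a suffix $Q_2$ whose lengths differ by at most one
\State compute a basis $B$ of $F\cup Q_1$ and its family of components $\mathcal C$
\State solve the instances in Lemma~\ref{lem:split}(ii) and (iii) recursively
\State \Return the union described in Lemma~\ref{lem:split}
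\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:compress}
In a call that reaches line~\ref{line:compressed}, lines~\ref{line:delete}--\ref{line:compressed} preserve the solution and the potential. Afterwards, the instance has $O(\Psi)$ vertices and edges.
\end{lemma}

\begin{proof}
The edges deleted at line~\ref{line:delete} are spanned by $F$ and give no pieces. Consider the replacement of a component $X$. An edge of $(F\setminus F[X])\cup Q$ is not induced by $X$, and its ends lie in a piece other than $X$. So it has no end in $X\setminus S$. Lemma~\ref{lem:replace} therefore applies with $J=(F\setminus F[X])\cup Q'$ for every $Q'\subseteq Q$, and the solution is unchanged.

The case $Q'=\emptyset$ shows that the piece $X$ is replaced by the new vertex set and that all other pieces stay the same. The removed vertices and the new vertices all have $p(v)=1$, so $\Psi$ is unchanged. The vertices with $p(v)=0$ are isolated and lie in no block, so they affect neither the solution nor the potential.

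After line~\ref{line:compressed}, every vertex and every edge belongs to a piece. A piece with $j$ vertices satisfying $p(v)\ge2$ accounts for $O(j+1)$ vertices and edges. Since $p\ge|Q|\ge2$, we have $p+\sum_{v:\,p(v)\ge2}p(v)\le2\Psi$, which gives the size bound.
\end{proof}

\begin{lemma}\label{lem:potential}
The recursive instances created by one call have nonnegative potentials, whose sum is at most the potential of that call.
\end{lemma}

\begin{proof}
Let $(V,F,Q)$ be the instance after line~\ref{line:compressed}, and call its pieces \emph{old}. Use $p_C$ and $p_C(v)$ for the instance $(C,F[C],Q_1[C])$, and $p'$ and $p'(v)$ for $(V,B,Q_2)$.

A component of $F$ is a block of any basis of $F\cup Q_1$ containing $F$. By Lemma~\ref{lem:blocks}(i) and (iv), it lies in exactly one member of $\mathcal C$ and shares fewer than $r$ vertices with each of the others. Hence the components of $(C,F[C])$ are the components of $F$ contained in $C$, and no other component of $F$ induces an edge inside $C$. So all pieces of the instance on $C$ are old, and different members of $\mathcal C$ use different old pieces. The pieces of $(V,B,Q_2)$ are the members of $\mathcal C$ and the sets of ends of some edges induced by no member. The latter are old pieces not used so far. Therefore
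\begin{equation}\label{eq:pieces}
p'+\sum_{C\in\mathcal C}(p_C-1)\le p,
\qquad
p'(v)+\sum_{C\in\mathcal C:\,v\in C}(p_C(v)-1)\le p(v).
\end{equation}

We claim that $p_C(v)\ge1$ for every $v\in C$. This is clear if an edge of $B[C]$ is incident with $v$. Otherwise, $f_B(C-v)=\ell-k<\ell$, so $|C-v|<r$. Then $B[C]$ is empty and $k|C|=\ell$. Thus $C$ is a block of $F$, and it is a piece containing $v$.

It follows that $p_C\ge1$ for all $C$. Also $p'\ge1$, because $Q_2$ is nonempty. So all the potentials are nonnegative. If $v$ lies in a member of $\mathcal C$, then $p'(v)\ge1$, and~\eqref{eq:pieces} bounds the total contribution of $v$ to the new potentials by $p(v)-1$. For any other vertex, $p'(v)\le p(v)$. Adding these bounds to the first inequality of~\eqref{eq:pieces} proves the lemma.
\end{proof}

\begin{theorem}\label{thm:weighted}
For fixed $0\le\ell<2k$, a maximum-weight sparse subgraph, or a basis of maximum or minimum weight, can be found in time
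\[
O(T_{MF}(\mu)\log^2\mu+\mu\log^7\mu)\subseteq O(\mu^{1+o(1)}).
\]
The weights are used only in comparisons. A purely combinatorial implementation takes $O(\mu^{3/2}\log^2\mu)$ time.
\end{theorem}

\begin{proof}
Sort the edges by weight in the appropriate direction to form $Q$. For a maximum-weight sparse subgraph, first discard the edges of negative weight. By Lemmas~\ref{lem:split} and~\ref{lem:compress}, Algorithm~\ref{alg:greedy} applied to $(V,\emptyset,Q)$ returns the output of the matroid greedy algorithm, which is optimal.

The recursion has depth $O(\log\mu)$, and the initial potential is $O(\mu)$. By Lemma~\ref{lem:potential}, the potentials at each depth sum to $O(\mu)$. By Lemma~\ref{lem:compress}, the instances that pass line~\ref{line:compressed} at one depth then have total size $O(\mu)$. By Lemma~\ref{lem:blocks}(i) and (ii), the inputs that they hand to the next depth also have total size $O(\mu)$.

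Each call uses Theorem~\ref{thm:basis} at most twice and otherwise takes linear time. One depth therefore costs $O(T_{MF}(\mu)\log\mu+\mu\log^6\mu)$, and the stated bounds follow.
\end{proof}

\end{document}
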